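\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{THEOREM}{Theorem}
\newtheorem{LEMMA}[THEOREM]{Lemma}

\begin{document}
\begin{center}
\Large\textbf{The dilute hyperbolic Sutherland gas:
action-angle duality and relaxation to the generalized Gibbs ensemble}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We prove that the classical hyperbolic Sutherland gas, started at positive
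density from a family of states far from equilibrium, converges locally in
distribution to the \emph{generalized Gibbs ensemble} selected by its
conserved quantities. The initial states are ideal gases in quasi-particle
coordinates, with an arbitrary bounded periodic density profile. The density
is subject to explicit conditions that do not depend on time. The proof rests
on action-angle duality, which also gives an exact description of the limit
state as a thinning of a Poisson process.
\end{abstract}

\section{Introduction}

The action-angle duality of Ruijsenaars \cite{Ru} reduces the motion of
hyperbolic Sutherland particles to the diagonalization of an explicit matrix.
It was derived by symplectic reduction in \cite{FK}. Pusztai \cite{Pu}
extended it to the $BC_n$ model with three couplings, and pointed to solitons
and random matrices as the subjects in which such variables are needed. Both
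subjects lead to many particles with random data. The basic dynamical question
in that regime is whether an integrable gas forgets how it was prepared. In
this paper we use duality to show that it does.

We work with the translation invariant model
\begin{equation}
H=\frac12\sum_{k=1}^n p_k^2+\sum_{j<k}\frac{g^2}{4\sinh^2((q_j-q_k)/2)},
\qquad q_1>\dots>q_n,\quad g>0 .
\end{equation}
Its Lax matrix $L$ has the entries $L_{kk}=p_k$ and
$L_{jk}=\ri g/(2\sinh((q_j-q_k)/2))$. The eigenvalues
$\lambda_1,\dots,\lambda_n$ of $L$ are the \emph{rapidities}. Every function
$\tr V(L)$ is conserved, so in general the gas cannot approach a thermal state.
It is expected to approach, locally, a generalized Gibbs ensemble (GGE) with
weight $e^{-\tr V(L)}$, where $V$ is determined by the initial density of
rapidities. This hypothesis \cite{RDYO} underlies generalized hydrodynamics
\cite{CDY,BCDF}. For the present model, its ensembles and their thermodynamic
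Bethe Ansatz equations, see \cite{Sp}.

Convergence to such a state is known for the ideal gas and for hard rods
\cite{DS,BDS}, and for harmonic crystals \cite{DKS}. For a smooth interaction,
the closest rigorous results known to us are those of Aggarwal \cite{Ag1,Ag2},
who established the scattering relation and the effective velocities of
quasi-particles in the Toda lattice. There the system is in equilibrium from
the start. We are not aware of an earlier proof of relaxation to a GGE for a
classical gas with a smooth pair potential.

To describe our initial states, let
\begin{equation}
\phi(\lambda)=\log(1+g^2/\lambda^2),\qquad \phi_{ij}=\phi(\lambda_i-\lambda_j)
\end{equation}
be the two-body scattering shift. Terms with coinciding rapidities are omitted
from all sums. A phase point is specified by its rapidities and by angle
variables $\theta_i$, recalled in Section~2. With a finite set of marked points
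$(x_i,\lambda_i)$ we associate the phase point with angles
\begin{equation}
\theta_i=x_i+\sum_{j:\,x_j>x_i}\phi_{ij}.
\label{glue}
\end{equation}
When the $x_i$ are far apart, this places a particle of momentum close to
$\lambda_i$ near each $x_i$. We let the marked points be a \emph{Poisson process}
with intensity
\begin{equation}
w(x)\rho(\lambda)\,\dd x\,\dd\lambda,\qquad |x|\le N .
\label{data}
\end{equation}
Put $\sigma=1-\phi*\rho$, and define the effective velocity $v$ by
\begin{equation}
\sigma v=\lambda-\phi*(\rho v),
\label{veff}
\end{equation}
which is the equation of soliton gas theory \cite{El,Sp}. We assume throughout:
\begin{itemize}
\item[(A1)] $\rho\ge0$ is a non-zero $C^2$ function of compact support, and
$\eta:=\max\phi*\rho<1/3$;
\item[(A2)] $v$ is $C^2$ and $v'>0$ on a compact interval $J$ whose interior
contains the support of $\rho$;
\item[(A3)] $w\ge0$ is bounded, and $\int_a^b(w-1)\,\dd x$ is bounded
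uniformly in $a,b$.
\end{itemize}
Since $\eta<\min\sigma$, equation \eqref{veff} has a unique solution that is
bounded on $J$. Conditions (A1) and (A2) hold for every sufficiently small
multiple of a given profile $\rho$, because $v$ then tends to the identity in
$C^2(J)$. Condition (A3) admits every bounded periodic $w\ge 0$ of mean one,
including profiles that vanish on long intervals.

Our main result is Theorem~\ref{Tmain}. It says that \emph{as $t\to\infty$,
with $N\ge C_0t$, the trajectories near the origin converge in distribution to
those of the GGE with}
\begin{equation}
V=-\log m-\phi*m,\qquad P=\int m\,\dd\lambda,\qquad m=\rho/\sigma ,
\label{TBA}
\end{equation}
\emph{where $P$ is the pressure.} The limit does not depend on $w$, and its
density of rapidities is $\rho$. No time average is taken and no noise is
added. The density stays fixed while $t\to\infty$, so this is not a kinetic
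limit. The theorem falls short of the full hypothesis in two ways. The gas
must satisfy (A1) and (A2), and the initial independence is imposed on
$(x_i,\lambda_i)$, not on $(q_k,p_k)$.

Section~2 collects the facts on duality and on Poisson processes that we need.
In Section~3 we construct the GGE by thinning a Poisson process. The
coordinates used there are akin to the rod and flea pictures of
\cite{DYC,DHY}, but they are exact for the Sutherland model. Section~4 contains
the proof of relaxation. The difficulty is that each particle has accumulated
of order $t$ random shifts, and that the shifts decide which particles meet. We
resolve this circularity in three successive strips of the $(x,\lambda)$-plane.
In the last strip the angles become independent, and the GGE can be read off.
Section~5 discusses the result.

\section{Preliminaries}

We use the following theorem \cite{Ru,FK}. For distinct real $\lambda_i$ and
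real $\theta_i$, the matrix
\begin{equation}
A_{ij}=e^{(\theta_i+\theta_j)/2}\frac{\ri g}{\ri g+\lambda_j-\lambda_i}
\end{equation}
is positive definite. Its eigenvalues are $e^{q_1},\dots,e^{q_n}$, where
$(q,p)$ is a phase point with rapidities $\lambda_i$. This gives a bijection
between phase points and unordered sets $\{(\lambda_i,\theta_i)\}$, under which
$\dd q\,\dd p=\dd\lambda\,\dd\theta$ and the flow of $H$ is
$\theta_i\mapsto\theta_i+t\lambda_i$. (The canonical angles of \cite{Ru} are
$\theta_i-\frac12\sum_j\phi_{ij}$. The shift preserves volume.)

Expanding $\det(1+e^{-s}A)$ in principal minors and using Cauchy's determinant
formula, we get
\begin{equation}
Z(s,t):=\prod_k\bigl(1+e^{q_k(t)-s}\bigr)
=\sum_I\exp\Bigl(\sum_{i\in I}(\theta_i+t\lambda_i-s)
-\sum_{\{i,j\}\subset I}\phi_{ij}\Bigr).
\label{Z}
\end{equation}
The sum runs over all sets $I$ of particles. Fix $t$, and define the
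\emph{field} of particle $i$ by
\begin{equation}
h_i(I)=\theta_i+t\lambda_i-\sum_{j\in I}\phi_{ij}.
\end{equation}
Choose a reference set $I_0$, and put $\eps_i=-1$ on $I_0$ and $\eps_i=1$ off
$I_0$. In $Z(s,t+u)$, the ratio of the term $I=I_0\triangle F$ to the term
$I_0$ is
\begin{equation}
\exp\Bigl(\sum_{i\in F}\eps_i\bigl(h_i(I_0)+u\lambda_i-s\bigr)
-\sum_{\{i,j\}\subset F}\eps_i\eps_j\phi_{ij}\Bigr).
\label{flip}
\end{equation}
We say that the particles of $F$ are flipped. For a set $\cA$ of particles,
let $Z_\cA(s,u)$ be the sum of those terms of $Z(s,t+u)$ for which
$F\subset\cA$. It depends on $I_0$ only through $I_0\setminus\cA$.

\begin{LEMMA}\label{Lflip}
Assign distinct depths $d_i$ to the particles of $\cA$, and let
$\cC=\{i\in\cA: d_i\le d\}$. Define the cost
\[
c_i=-\eps_ih_i(I_0)-\sum_{j\in\cA:\ \eps_j=-\eps_i,\ d_j<d_i}\phi_{ij}.
\]
If $s,u\in\bC$ and $|s|,|u|,|\lambda_i|\le K$, then the terms of $Z_\cA$ that
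are absent from $Z_\cC$ have total modulus at most
\[
\Bigl[\exp\Bigl(e^{K+K^2}\sum_{i\in\cA\setminus\cC}e^{-c_i}\Bigr)-1\Bigr]
Z_\cC(\operatorname{Re}s,\operatorname{Re}u).
\]
\end{LEMMA}

\begin{proof}
Flip the particles of $F$ in order of increasing depth. Since $\phi\ge0$,
formula \eqref{flip} shows that flipping $i$ multiplies the modulus by at most
$e^{K+K^2-c_i}$. Now sum over $F\cap\cC$ and over the non-empty sets
$F\setminus\cC$.
\end{proof}

For a finite set $\xi=\{(x_i,\lambda_i)\}$, take the angles \eqref{glue},
$t=0$ and $I_0=\{i:x_i>0\}$. We denote by $\cZ[\xi](s,u)$ the sum of
\eqref{flip} over all $F$. Here
\begin{equation}
h_i(I_0)=x_i+\sum_j\phi_{ij}\bigl(\one_{x_j>x_i}-\one_{x_j>0}\bigr)
\end{equation}
involves only the points between $0$ and $x_i$. The series over finite $F$
therefore makes sense for locally finite $\xi$ as well. With $d_i=|x_i|$ we have
\begin{equation}
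c_i= |x_i|-\sum_{j:\,|x_j|<|x_i|}\phi_{ij}.
\label{cost}
\end{equation}

For Poisson processes we refer to \cite{LP}. If a process has intensity $\pi$,
then $\bE\exp\sum_j f(\xi_j)=\exp\int(e^f-1)\,\dd\pi$. Markov's inequality
gives the following form of Bernstein's bound. If $S\ge1$ and
$\int(e^{|f|/4}-1-|f|/4)\,\dd\pi\le S$, then
\begin{equation}
\mathbb P\Bigl(\Bigl|\sum_jf(\xi_j)-\int f\,\dd\pi\Bigr|>S^{0.505}\Bigr)
\le2\exp(-S^{0.01}/64).
\label{Bern}
\end{equation}
It applies to $\phi$, because $e^{\phi/4}$ is locally integrable. We also use
Mecke's formula: the expectation of a sum over the points equals the
$\pi$-integral of the expectation with one test point added. Finally,
$|\phi'(\lambda)|\le2/|\lambda|$. The constants $C,c>0$ may depend on
$g,\rho,w$, but never on $t$ or $N$.

\section{The generalized Gibbs ensemble}

\subsection{Thinning a Poisson process}

Given marked points $(X_k,\Lambda_k)$, we say that the rapidity $\lambda$ is
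\emph{blocked} at $x$ if
\begin{equation}
\sum_{k:\,x<X_k\le x'}\phi(\lambda-\Lambda_k)>x'-x
\qquad\text{for some }x'>x .
\label{block}
\end{equation}
Let $\Pi$ be a Poisson process on $\bR^2$ with intensity
$m(\lambda)\,\dd x\,\dd\lambda$. By (A1), $\max\phi*m\le\eta/(1-\eta)<1/2$.
We can therefore fix $\kappa<1/2$ and $\gamma\in(0,1/4)$ such that
\begin{equation}
\sup_\lambda\int\bigl(e^{\gamma\phi(\lambda-\mu)}-1\bigr)m(\mu)\,\dd\mu
<\gamma\kappa .
\label{load}
\end{equation}
For every $\lambda$ and every interval $\Delta$ it follows that
\begin{equation}
\bE\exp\Bigl(\gamma\sum_{(X,\Lambda)\in\Pi,\ X\in\Delta}\phi(\lambda-\Lambda)\Bigr)
\le e^{\gamma\kappa|\Delta|}.
\label{expmom}
\end{equation}

\begin{LEMMA}\label{Lthin}
Almost surely there is a unique subset $\Pi^*\subset\Pi$ such that a point
$(X,\Lambda)\in\Pi$ belongs to $\Pi^*$ exactly when $\Pi^*$ does not block
$\Lambda$ at $X$. The process $\Pi^*$ is translation invariant, with intensity
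$\rho(\lambda)\,\dd x\,\dd\lambda$.
\end{LEMMA}

\begin{proof}
The \emph{reach} of $(X,\Lambda)\in\Pi$ is the supremum of those $x'$ for which
\eqref{block} holds with $(x,\lambda)=(X,\Lambda)$, the sum being taken over all
of $\Pi$. If there is no such $x'$, the reach is $X$. By \eqref{expmom} and a
union bound over integer lengths, the reach of a test point exceeds $X+r$ with
probability at most $Ce^{-cr}$.

Call an integer a \emph{cut} if no point to its left reaches beyond it. For
large $K$, with probability at least $1/2$ no point to the left of $-K$ reaches
beyond $0$. This event survives the deletion of the points in $[-K,0]$. Hence
$0$ is a cut with probability at least $e^{-KP}/2$, and by ergodicity there are
arbitrarily large cuts. To the left of a cut, the status of a point depends
only on the points between it and the cut. It is thus determined recursively.
This proves existence, uniqueness and invariance.

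Let $\pi(\lambda)$ be the probability that $\lambda$ is not blocked at $0$.
Blocking depends only on points to the right, so $\Pi^*$ has intensity $m\pi$.
Consider the function
\begin{equation}
a_\lambda(x)=x+\sum_{X_k>x}\phi(\lambda-\Lambda_k),
\label{level}
\end{equation}
which for $\Pi^*$ is defined up to a constant. As $x$ decreases, the running
minimum $\inf_{x'\ge x}a_\lambda(x')$ falls at unit speed where $\lambda$ is not
blocked, and is constant elsewhere. It differs from $a_\lambda$ by a finite
stationary process. Comparing mean slopes gives $\pi=1-\phi*(m\pi)$. This
equation has only one bounded solution, since $\max\phi*m<1$, and $\sigma$ is a
solution. So $m\pi=\rho$.
\end{proof}

The next lemma will be used twice. All rapidities in it lie in $J$.

\begin{LEMMA}\label{Lconv}
The series $\cZ[\Pi^*]$ almost surely converges to an entire function of
$(s,u)$. Moreover, let $\Pi_t$ be marked point processes with finite subsets
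$\Pi_t^*$, and suppose the following as $t\to\infty$.
\begin{itemize}
\item[(i)] $\Pi_t$ converges in distribution to $\Pi$ on bounded windows.
\item[(ii)] For all intervals $\Delta_0$ and $\Delta$ with $|\Delta_0|=1$,
\[
\bE\sum_{(X,\Lambda)\in\Pi_t,\ X\in\Delta_0}
\exp\Bigl(\gamma\sum_{(X',\Lambda')\in\Pi_t^*,\ X'\in\Delta}
\phi(\Lambda-\Lambda')\Bigr)\le Ce^{\gamma\kappa|\Delta|}.
\]
\item[(iii)] In each bounded window, with probability tending to one, the
points of $\Pi_t^*$ are exactly the points of $\Pi_t$ not blocked by $\Pi_t^*$.
\end{itemize}
Then $\cZ[\Pi_t^*]\to\cZ[\Pi^*]$ in distribution, for the topology of locally
uniform convergence on $\bC^2$.
\end{LEMMA}

\begin{proof}
The pair $(\Pi,\Pi^*)$ also satisfies (ii), by \eqref{expmom}. From
\eqref{cost}, (ii) and $2\kappa<1$ we obtain
\[
\bE\sum_{|X_i|>R}e^{-\gamma c_i}\le Ce^{-\gamma(1-2\kappa)R},
\]
where the sum is over $\Pi^*$ or over $\Pi_t^*$. By Lemma~\ref{Lflip}, the
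series $\cZ[\Pi^*]$ converges. Furthermore, restricting the flips to $[-R,R]$
causes a relative error that tends to zero in probability as $R\to\infty$,
uniformly in $t$. The restricted sum depends only on the points in $[-R,R]$,
and it is continuous at almost every configuration of $\Pi^*$. So it remains to
show that $\Pi_t^*\to\Pi^*$ on $[-R,R]$.

Choose $R'$ so that $\Pi$ has a cut $x_0\in[R,R']$ with probability close to
one. By (ii), for large $R''$ it is unlikely, uniformly in $t$, that a point of
$\Pi_t$ in $[-R,R']$ satisfies \eqref{block} with some $x'>R''$. Couple the
processes so that $\Pi_t\to\Pi$ on $[-R,R'']$. The finitely many inequalities
that matter there are almost surely strict for $\Pi$. Hence, for large $t$, no
point of $\Pi_t$ in $[-R,x_0)$ satisfies \eqref{block} with $x'\in(x_0,R'']$.
By (iii), the recursion starting at $x_0$ then makes the same decisions for
$\Pi_t$ as for $\Pi$.
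\end{proof}

\subsection{The ensemble in phase space}

Any phase point can be \emph{scanned} as follows. Let $x$ decrease from
$+\infty$, and let $a_\lambda(x)$ be given by \eqref{level}, with the sum over
the particles that have arrived so far. Particle $i$ arrives at the first point
$X_i$ where $a_{\lambda_i}(X_i)=\theta_i$. Thus
\begin{equation}
\theta_i=X_i+\sum_{X_k>X_i}\phi_{ik},
\label{pivot}
\end{equation}
and the numbers $e^{X_i}$ are the pivots in the Cholesky decomposition of $A$
with diagonal pivoting. Up to null sets, a sequence $(X_i,\lambda_i)$ arises in
this way exactly when no $\lambda_i$ is blocked at $X_i$. Indeed, this says that
$a_{\lambda_i}$ attains a new minimum at $X_i$. The change of variables
\eqref{pivot} is a shear, so it preserves volume.

Label the particles in order of arrival, and set
\begin{equation}
W(\lambda)=\sup_{x\ge X_n}\Bigl(\sum_{X_k\le x}\phi(\lambda-\lambda_k)-(x-X_n)\Bigr),
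\qquad
\cL=-X_n+\frac1P\int mW\,\dd\lambda .
\end{equation}

\begin{THEOREM}\label{TGGE}
With $V$ and $P$ as in \eqref{TBA},
\begin{equation}
\Gamma_n=e^{-\tr V(L)-P\cL}\,\one_{\max_i\theta_i<0}\,\dd q\,\dd p
\label{GGE}
\end{equation}
is a probability measure. With $\Gamma_n$-probability tending to one,
\[
q_1=O(\log n),\qquad \cL=q_1-q_n+O(\log n).
\]
If $s_n\to-\infty$ and $s_n/n\to0$, then $Z(s_n+s,u)$, divided by one of its
terms, converges in distribution to $\cZ[\Pi^*](s,u)$.
\end{THEOREM}

Thus $\Gamma_n$ is the GGE at pressure $P$. The indicator is a wall at the
origin, $\cL$ is the length of the gas, and $\cZ[\Pi^*]$ describes the bulk.

\begin{proof}
Apply the thinning rule to $\Pi\cap\{x<0\}$, and keep the first $n$ accepted
points. On the set of sequences without blocking, their density is
$\prod_km(\lambda_k)\exp(-\int mU\,\dd\lambda)$. Here $U(\lambda)$ is the
measure of the set of $x\in(X_n,0)$ at which $\lambda$ is not blocked. This is
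the total fall of the running minimum of $a_\lambda$, so
\[
U(\lambda)=-X_n-\sum_k\phi(\lambda-\lambda_k)+W(\lambda).
\]
The density is therefore $\exp(-\sum_kV(\lambda_k)-P\cL)$. Since
$X_1=\max_i\theta_i$, this identifies the law of the $n$ points with
\eqref{GGE}. After translation by $-s_n$ they satisfy the hypotheses of
Lemma~\ref{Lconv}, which proves the last assertion.

To estimate the length, note that $e^{X_1}\le e^{q_1}\le\tr A\le n$. Also,
$q_n\le X_n$, since no pivot is smaller than the least eigenvalue, and
\[
e^{-q_n}\le\tr A^{-1}=\sum_i\exp\Bigl(-X_i+\sum_{j>i}\phi_{ij}\Bigr).
\]
By Lemma~\ref{Lthin} and the existence of cuts, $|X_n|\le Cn$ with probability
tending to one. Apply \eqref{expmom} and a union bound to the subintervals of
$[-Cn,0]$ with integer endpoints. This gives
$\sum_{j>i}\phi_{ij}\le X_i-X_n+O(\log n)$ for all $i$, and
$\int mW\,\dd\lambda=O(\log n)$. Finally, $X_1$ is bounded in probability.
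\end{proof}

\section{Relaxation of the gas}

From now on the initial state is given by \eqref{glue} and \eqref{data}, with
$N\ge C_0t$ and $C_0=1+\max_J|v|$, and $t$ is large. The fields become
$h_i(I)=h(x_i,\lambda_i;I)$, where
\begin{equation}
h(x,\lambda;I)=x+t\lambda+\sum_j\phi(\lambda-\lambda_j)
\bigl(\one_{x_j>x}-\one_{j\in I}\bigr).
\label{field}
\end{equation}
We use the predicted position $y=x+tv(\lambda)$ and the scales
\begin{equation}
D_1=t^{0.51},\qquad D_2=t^{0.27},\qquad D_3=t^{0.15}.
\end{equation}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement
has probability at most $C\exp(-t^c)$. Suppose that an estimate holds w.o.p.\
for each test point, uniformly over a region of polynomial intensity. By
Mecke's formula it then holds w.o.p.\ for all particles in that region at once.

A set $\cA$, together with a reference set, is called \emph{sufficient} if the
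terms of $Z(s,t+u)$ absent from $Z_\cA$ have total modulus
$o(1)Z_\cA(\operatorname{Re}s,\operatorname{Re}u)$ in probability, uniformly
for bounded $s,u$. Every set containing a sufficient set is sufficient.

\subsection{The first strip}

\begin{LEMMA}\label{Lzero}
Let $I_0=\{j:y_j>0\}$. For each test point with $|x|\le N$ and $\lambda\in J$,
w.o.p.
\begin{equation}
h(x,\lambda;I_0)=\sigma(\lambda)y+O\bigl((t+|y|)^{0.505}\bigr).
\label{h0}
\end{equation}
The set $\{i:|y_i|\le D_1/2\}$, with reference set $I_0$, is sufficient.
\end{LEMMA}

\begin{proof}
A particle contributes to \eqref{field} only if $x_j$ lies between $x$ and
$-tv(\lambda_j)$. By (A3) and \eqref{veff}, the mean of the field is, up to
$O(1)$,
\begin{equation}
x+t\lambda-\int\phi(\lambda-\mu)\rho(\mu)\bigl(tv(\mu)+x\bigr)\,\dd\mu
=\sigma(\lambda)y .
\label{mean}
\end{equation}
Now \eqref{Bern}, with $S=C(t+|y|)$, gives \eqref{h0}.

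Take $|y_i|$ as the depth. The sum subtracted in the definition of $c_i$ has
mean at most $\eta|y_i|+O(1)$, and it obeys the same deviation bound. The
failure probabilities are integrable in $y$. Hence, w.o.p., all particles with
$|y_i|>D_1/2$ have
\[
c_i\ge(1-2\eta-o(1))|y_i|\ge|y_i|/4 .
\]
The mean number of particles in a unit interval of $y$ is bounded, so
Lemma~\ref{Lflip} applies.
\end{proof}

Choose a closed interval $J'$ in the interior of $J$, with the support of
$\rho$ in the interior of $J'$, and put $\cX=-t\,v(J')$. We use $(x,y)$ as
coordinates on the strip
\[
R_1=\{x\in\cX,\ |y|\le D_1\},
\]
which contains all particles with $|y|\le D_1$. On this strip
$\lambda=\lambda(x,y)=v^{-1}((y-x)/t)$. It differs by $O(D_1/t)$ from the
\emph{label} $\ell(x)=\lambda(x,0)$. We abbreviate
\[
\ell_i=\ell(x_i),\qquad \sigma_i=\sigma(\ell_i),\qquad
\psi_{ij}=\phi(\ell_i-\ell_j).
\]
The intensity of the particles in $R_1$ is
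\begin{equation}
\nu_t(\dd x)\,\dd y+O(D_1/t^2)\,\dd x\,\dd y,\qquad
\nu_t(\dd x)=\frac{\rho(\ell(x))\,w(x)}{t\,v'(\ell(x))}\,\dd x .
\label{intensity}
\end{equation}
By (A3), the image of $\nu_t$ under $\ell$ has a bounded density and converges
weakly to $\rho\,\dd\lambda$. Consequently
\begin{equation}
\int\phi(\lambda-\ell(x'))\,\nu_t(\dd x')=\phi*\rho(\lambda)+o(1)
\qquad\text{uniformly on }J .
\label{nut}
\end{equation}
Let $h^{\rm out}(x,y)$ denote $h(x,\lambda(x,y);I_0)$ with the particles of
$R_1$ left out of the sum.

\begin{LEMMA}\label{Lreg}
For each $x\in\cX$, w.o.p.
\begin{equation}
|\partial_yh^{\rm out}(x,y)-\sigma(\ell(x))|\le t^{-0.48}
\qquad\text{for all }|y|\le D_1/2 .
\label{slope}
\end{equation}
For each $(x,y)\in R_1$, w.o.p.
\begin{equation}
\sum_{j\in R_1}\bigl|\phi(\lambda(x,y)-\lambda_j)-\phi(\ell(x)-\ell_j)\bigr|
\le t^{0.03}.
\label{freeze}
\end{equation}
\end{LEMMA}

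\begin{proof}
Fix $|y|\le D_1/2$ and write $\lambda=\lambda(x,y)$. A particle outside $R_1$
contributes only if $x_j-x$ and $y_j$ have opposite signs. In that case
\[
t|v(\lambda)-v(\lambda_j)|=|y-y_j|+|x-x_j| ,
\]
so $|\lambda-\lambda_j|\ge cD_1/t$ and $|x-x_j|\le Ct|\lambda-\lambda_j|$. The
terms of $\partial_\lambda h^{\rm out}$ are therefore $O(t/D_1)$, and their
total variance is $O(t\log t)$. By \eqref{Bern}, applied after rescaling, the
deviation from the mean is at most $t^{0.505}$ w.o.p.

The signed $w$-measure of the contributing positions with rapidity $\mu$
differs from $-tv(\mu)-x$ by $O(D_1)$, and it vanishes for
$|\mu-\lambda|<cD_1/t$. Compare the mean with the principal value integral
obtained by differentiating \eqref{mean}. The region $|\mu-\lambda|\ge cD_1/t$
gives an error $O(D_1\log t)$. The remaining region gives $O(D_1)$, because
$\phi'$ is odd and $\rho(\mu)(tv(\mu)+x)$ has Lipschitz constant $O(t)$. Hence
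\[
\bE\,\partial_\lambda h^{\rm out}=t\sigma(\lambda)v'(\lambda)+O(D_1\log t).
\]
Dividing by $tv'(\lambda)$ proves \eqref{slope} at the given $y$, with error
$O(t^{-0.49}\log t)$. There are $O(t)$ contributing particles w.o.p., and each
has second $y$-derivative $O(D_1^{-2})$. A grid of mesh $1/t$ now gives all $y$.

For \eqref{freeze}, note that $|a-b|\le\delta$ implies
\[
e^{|\phi(a)-\phi(b)|/8}\le\tfrac12(1+\delta/|a|)^{1/2}+\tfrac12(1+\delta/|b|)^{1/2}.
\]
We take $\delta=CD_1/t$. Both the rapidities and the labels in $R_1$ have
intensity $O(D_1)$. If $f$ denotes the summand, it follows that
$\int(e^{f/8}-1)\,\dd\pi=O(D_1\delta\log t)=O(t^{0.02}\log t)$. This bounds the
mean, and \eqref{Bern} bounds the deviation.
\end{proof}

\subsection{Two narrower strips}

The prediction $y$ is accurate only to about $\sqrt t$. We improve it by using
the particles that have already been found to be far away. For a function
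$\tau$ on $\cX$, extended by zero, let $I_\tau=\{j:y_j>\tau(x_j)\}$.

\begin{LEMMA}\label{Lstrips}
There are random functions $\tau_0=0,\tau_1,\tau_2$ and nested strips
\[
R_k=\{x\in\cX,\ |y-\tau_{k-1}(x)|\le D_k\},\qquad k=1,2,3,
\]
such that $\tau_k$ is determined by the particles outside $R_k$, and the
following hold. W.o.p., all particles of $R_2$ satisfy
\begin{equation}
h_i(I_{\tau_2})=\sigma_i\bigl(y_i-\tau_2(x_i)\bigr)+O(t^{0.146}).
\label{h2}
\end{equation}
The set $\cC=\{i:|y_i-\tau_2(x_i)|\le t^{0.147}\}$, with reference set
$I_{\tau_2}$, is sufficient.
\end{LEMMA}

\begin{proof}
For $|\tau|\le D_1/2$ define the residual
\[
e_\tau(x)=h^{\rm out}(x,0)+\sigma(\ell(x))\tau(x)
+\sum_{j\in R_1}\phi(\ell(x)-\ell_j)\bigl(\one_{x_j>x}-\one_{j\in I_\tau}\bigr).
\]
By Lemma~\ref{Lreg}, w.o.p.\ all particles with $|y_i|\le D_1/2$ satisfy
\begin{equation}
h_i(I_\tau)=\sigma_i\bigl(y_i-\tau(x_i)\bigr)+e_\tau(x_i)+O(t^{0.03}),
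\label{htau}
\end{equation}
simultaneously for all such $\tau$. We construct the $\tau_k$ so that, for each
$x\in\cX$, w.o.p.
\begin{equation}
|e_{\tau_k}(x)|\le t^{-0.004}D_{k+1},\qquad k=0,1,2 .
\label{resid}
\end{equation}
For $k=0$ this follows from \eqref{h0} with $y=0$ and from \eqref{freeze}.

Suppose that $\tau_{k-1}$ has been constructed, where $k=1$ or $2$. Let
$\cF_k$ be the $\sigma$-field generated by the particles outside $R_k$, and let
$\bE_k$ be the conditional expectation. Given $\cF_k$, the particles in $R_k$
are still Poisson with intensity \eqref{intensity}. Their labels have intensity
$O(D_k)$, whatever the shape of the strip. By \eqref{Bern}, if $\tau$ is
$\cF_k$-measurable, then w.o.p.
\begin{equation}
e_\tau(x)-\bE_ke_\tau(x)=O(D_k^{0.505}).
\label{fluct}
\end{equation}
Let $f(x)$ be $\bE_ke_{\tau_{k-1}}(x)$, truncated at $\pm2t^{-0.004}D_k$. For
each $x$ the truncation is inactive w.o.p. Solve the linear equation
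\begin{equation}
\sigma(\ell(x))\chi(x)+\int\phi(\ell(x)-\ell(x'))\chi(x')\,\nu_t(\dd x')=-f(x).
\label{dress}
\end{equation}
By \eqref{nut}, the integral operator has norm at most $\eta+o(1)<\min\sigma$
on bounded functions. The Neumann series gives
$\sup|\chi|\le Ct^{-0.004}D_k$. Put $\tau_k=\tau_{k-1}+\chi$. Then
$R_{k+1}\subset R_k$, and the sets $I_{\tau_k}$ and $I_{\tau_{k-1}}$ differ only
where $|y-\tau_{k-1}|=o(D_k)$.

Raising the threshold by $\chi$ changes $\bE_ke_\tau$ by the left side of
\eqref{dress}. The error term in \eqref{intensity} adds only
$O(D_kD_1/t)=O(t^{0.02})$. So $\bE_ke_{\tau_k}(x)=O(t^{0.02})$ w.o.p. Since
$D_k^{0.505}=o(t^{-0.004}D_{k+1})$, estimate \eqref{fluct} gives \eqref{resid}.

Adding a test point inside $R_k$ does not change $\tau_k$. Mecke's formula,
applied given $\cF_k$, therefore shows that w.o.p.\ \eqref{resid} holds at
$x=x_i$ for all particles of $R_k$. With \eqref{htau} this proves \eqref{h2}.

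Finally we apply Lemma~\ref{Lflip} twice, with reference set $I_{\tau_k}$ and
depth $d_i=|y_i-\tau_k(x_i)|$. For $k=1$ we pass from $\{|y|\le D_1/2\}$ to
$R_2$, and for $k=2$ from $R_2$ to $\cC$. For each discarded particle,
\eqref{htau} and \eqref{resid} give $-\eps_ih_i=(\sigma_i+o(1))d_i$. The sum
subtracted in $c_i$ is at most $(\eta+o(1))d_i$ w.o.p., by \eqref{freeze},
\eqref{nut} and \eqref{Bern} given $\cF_k$. Hence $c_i\ge d_i/4\ge t^{0.147}/4$.
There are only polynomially many such particles.
\end{proof}

For the particles of $R_3$ put $z_i=y_i-\tau_2(x_i)\in[-D_3,D_3]$. Let $\cF_3$
be generated by the particles outside $R_3$. The strip is now so thin that the
interaction no longer depends appreciably on the $z_i$.

\begin{LEMMA}\label{Laux}
There are numbers $\beta_i$, determined by $\cF_3$ and the positions $x_j$ of
the particles in $R_3$, with the following properties.
\begin{itemize}
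\item[(a)] Up to a common factor of the form $e^{A+Bs+B'u}$, the terms of
$Z_{R_3}(s,u)$ equal those of the function \eqref{Z} for the auxiliary system
with rapidities $\ell_i$ and angles $\vartheta_i=\beta_i+\sigma_iz_i$, $i\in R_3$.
The relative error is $o(1)$ in probability, uniformly in the terms and for
bounded $s,u$.
\item[(b)] With probability tending to one,
$\beta_i=\sum_{j\in R_3:\,z_j>0}\psi_{ij}+O(t^{0.146})$ for all $i\in R_3$.
\item[(c)] Given $\cF_3$, the law of $\{(x_i,z_i)\}$ is within $o(1)$, in total
variation, of the Poisson process with intensity $\nu_t(\dd x)\,\dd z$ on
$|z|\le D_3$.
\end{itemize}
\end{LEMMA}

\begin{proof}
Part (c) follows from \eqref{intensity}, since the intensities differ by
$O(D_3D_1/t)=o(1)$ in $L^1$.

Let $h^{\rm far}(x,y)$ be $h(x,\lambda(x,y);I_{\tau_2})$ with the particles of
$R_3$ left out. This function is $\cF_3$-measurable. Define
\[
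\beta_i=h^{\rm far}(x_i,\tau_2(x_i))+\sum_{j\in R_3:\,x_j>x_i}\psi_{ij}.
\]
In $Z_{R_3}$, particle $i$ has the angle
$h^{\rm far}(x_i,y_i)+\sum_{j\in R_3:\,x_j>x_i}\phi_{ij}$. For (a) it therefore
suffices to show that three sums over $R_3$ tend to zero in probability:
\begin{equation}
\sum_i|\lambda_i-\ell_i|,\qquad \sum_{i\ne j}|\phi_{ij}-\psi_{ij}|,\qquad
\sum_i\bigl|h^{\rm far}(x_i,y_i)-h^{\rm far}(x_i,\tau_2(x_i))-\sigma_iz_i\bigr| .
\label{three}
\end{equation}

The first sum is $O(D_3D_1/t)=o(1)$. With probability
$1-O(D_3^2t^{-0.4})$, all labels in $R_3$ are at least $t^{-0.4}$ apart. Then
$|\phi_{ij}-\psi_{ij}|\le Ct^{-0.49}/|\ell_i-\ell_j|$. On this event the second
sum has expectation $O(D_3^2t^{-0.49}\log t)=o(1)$.

In the third sum, $h^{\rm out}$ contributes $O(D_3^2t^{-0.48})=o(1)$, by
\eqref{slope}. It remains to treat the particles of $R_1\setminus R_3$. Let
$J_x$ be the interval of rapidities $\lambda(x,y)$ with
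$|y-\tau_1(x)|\le D_2$. It is $\cF_1$-measurable and has length $O(D_2/t)$. Let
$\omega(x)$ be the sum, over $j\in R_1\setminus R_3$, of the oscillations of
$\phi(\,\cdot-\lambda_j)$ on $J_x$. Extend this sum to all of $R_1$ and
condition on $\cF_1$. The rapidities in $R_1$ have intensity $O(D_1)$, so
\[
\bE\min(1,\omega(x))\le CD_1\frac{D_2}{t}\log t=Ct^{-0.22}\log t .
\]
The function $\omega$ is $\cF_3$-measurable. Conditioning on $\cF_3$ now gives
\[
\bE\sum_{i\in R_3}\min(1,\omega(x_i))\le CD_3t^{-0.22}\log t\to0 .
\]
This proves (a). The bounds on \eqref{three} also show that
$h_i(I_{\tau_2})=\vartheta_i-\sum_{j\in R_3:\,z_j>0}\psi_{ij}+o(1)$ uniformly in
$i$. Together with \eqref{h2}, this is (b).
\end{proof}

\subsection{The limit state}

\begin{THEOREM}\label{Tmain}
Assume (A1)--(A3). Start the Sutherland gas from the random state given by
\eqref{glue} and \eqref{data}, and let $t\to\infty$ with any $N=N(t)\ge C_0t$.
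There are random real numbers $A_t,B_t,B_t'$ such that
\begin{equation}
e^{A_t+B_ts+B_t'u}\prod_k\bigl(1+e^{q_k(t+u)-s}\bigr)\ \longrightarrow\ \cZ[\Pi^*](s,u)
\end{equation}
in distribution, locally uniformly on $\bC^2$. Consequently, for any real
$u_1,\dots,u_r$, the point processes $\sum_k\delta_{q_k(t+u_j)}$ converge
jointly in distribution, in the vague topology. Their limit is the bulk limit
of the corresponding processes in the generalized Gibbs ensemble \eqref{GGE}.
\end{THEOREM}

\begin{proof}
By Lemmas~\ref{Lstrips} and \ref{Laux}, we may work with the auxiliary system
and assume that $\{(x_i,z_i)\}$ has exactly the Poisson law of
Lemma~\ref{Laux}(c). We scan this system as in Section~3.2. Put $D=t^{0.148}$,
and call a particle \emph{outer} if $z_i>D$. For the other particles, called
\emph{inner}, define
\[
\vartheta_i'=\vartheta_i-\sum_{j\ {\rm outer}}\psi_{ij}.
\]
Condition on $\cF_3$, on all $x_i$, and on the set of outer particles. The
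$\vartheta_i'$ are then independent, and $\vartheta_i'$ is uniform on an
interval of length $\sigma_i(D_3+D)$. Denote its upper end by $T_i$. By
Lemma~\ref{Laux}(b), \eqref{nut} and \eqref{Bern}, with probability tending to
one we have, uniformly in $i$,
\begin{equation}
\vartheta_i'=\sigma_iz_i+\sum_{j:\,0<z_j\le D}\psi_{ij}+o(D)
=\sigma_iz_i+D\,\phi*\rho(\ell_i)+o(D).
\label{thetaprime}
\end{equation}
Since $\sigma+\phi*\rho=1$, it follows that $T_i=(1+o(1))D$. This last property
depends only on the conditioning, and we assume it from now on.

Scan the inner particles, with angles $\vartheta_i'$, from $x=2D$ down to
$x=-D$. Let $\Pi_t^*$ be the set of arrivals $(X_k,\ell_k)$, and put
\[
b_i(x)=\min\Bigl(T_i,\ \inf_{x'\ge x}a_{\ell_i}(x')\Bigr).
\]
Given the history of the scan, the angles of the particles that have not
arrived are independent. Each is uniform on the part of its interval below
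$b_i(x)$. Such a particle can arrive only when $a_{\ell_i}(x)=b_i(x)$, and it
then does so at the rate
\[
\bigl(\sigma_i(D_3+D)+b_i(x)-T_i\bigr)^{-1}.
\]
We have $-D\le b_i\le T_i\le2D$. This rate is therefore at most
$r_i=(\sigma_iD_3-3D)^{-1}$, and at least $(1-O(D/D_3))r_i$.

Accordingly, the scan can be realized with independent Poisson clocks. Give
each inner particle a clock of rate $r_i$. At a ring, a particle that has not
yet arrived and satisfies $a_{\ell_i}=b_i$ is accepted with the appropriate
probability, which is $1-O(D/D_3)$. Let $\Pi_t$ be the set of all rings, marked
by their labels. We check the hypotheses of Lemma~\ref{Lconv}, now averaging
over the labels as well.

The inner labels form a Poisson process with intensity $(D_3+D)\,\ell_*\nu_t$.
The rings thus have intensity $\dd x\,m_t(\dd\lambda)$, where
$m_t=(1+o(1))\sigma^{-1}\ell_*\nu_t$. The measures $m_t$ have bounded densities
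and converge weakly to $m\,\dd\lambda$. A given particle rings in a bounded
window with probability $O(1/D_3)$. This proves (i). The strict inequality
\eqref{load} holds for $m_t$ when $t$ is large. The particles that ring at
least once in an interval $\Delta$ form a Poisson process with intensity at most
$|\Delta|\,m_t$. So \eqref{expmom} holds for them, and Mecke's formula gives (ii).

Nothing arrives above $\max_iT_i=(1+o(1))D$. Hence \eqref{expmom} shows that,
for any given $x\in[-D,0]$, w.o.p.\ all inner particles satisfy
\begin{equation}
\sum_{k:\,X_k>x}\psi_{ik}\le\kappa(D-x)+o(D).
\label{total}
\end{equation}
In a bounded window this gives $a_{\ell_i}\le\kappa D+o(D)<T_i$. There the
condition $a_{\ell_i}=b_i$ just means that $\ell_i$ is not blocked. The expected
number of rings in the window that come from a particle which has rung before,
or that fail the acceptance test, is $O(D/D_3)=o(1)$. This proves (iii).
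Therefore
\begin{equation}
\cZ[\Pi_t^*]\longrightarrow\cZ[\Pi^*].
\label{last}
\end{equation}

It remains to see that the arrivals account for the whole function $Z$. An
inner particle that has not arrived by $x=-D$ satisfies, by \eqref{total},
\[
\vartheta_i'<a_{\ell_i}(-D)\le-(1-2\kappa)D+o(D).
\]
By \eqref{thetaprime} it has $z_i\le-cD$. The outer particles have $z_i>D$, and
$t^{0.147}=o(D)$. So the set $\cA$ of arrived particles contains the set $\cC$
of Lemma~\ref{Lstrips}, and is sufficient. Within $R_3\setminus\cA$, the
reference set $I_{\tau_2}$ consists exactly of the outer particles. By
\eqref{pivot} and Lemma~\ref{Laux}(a), the terms of $Z_\cA$ agree with those of
$\cZ[\Pi_t^*]$, up to a common exponential factor and a relative error $o(1)$.
Now \eqref{last} proves the first assertion.

For real $u$, the zeros of $s\mapsto Z(s,t+u)$ are the points
$q_k(t+u)+\ri\pi(2l+1)$, $l\in\mathbb Z$. The limit $\cZ[\Pi^*]$ is positive for
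real arguments, so it does not vanish identically in $s$. By Hurwitz's theorem
the zeros converge, with multiplicities. Theorem~\ref{TGGE} and the same
argument give the same limit in the bulk of $\Gamma_n$.
\end{proof}

\section{Discussion}

Theorem~\ref{Tmain} exhibits irreversible local behaviour in a reversible and
completely integrable gas. The whole profile $w$ is lost, and only the conserved
density $\rho$ survives. The initial states can be very far from the limit. For
example, let $w$ be even and of period $4a$, equal to $0$ on $(0,a)$ and to $2$
on $(a,2a)$. Then $\int_{-r}^rw\le8r/3$ for all $r$. By (A1), \eqref{cost} and
\eqref{Bern}, with probability tending to one as $a\to\infty$, all costs at time
zero exceed $|x_i|/10$. Lemma~\ref{Lflip} shows that any fixed neighbourhood of
the origin is then initially empty with high probability. For each fixed $a$,
the gas nevertheless converges to the translation invariant state $\cZ[\Pi^*]$.

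The proof shows where the randomness of the limit comes from. The particles
that meet at time $t$ start far apart, because $v$ is strictly increasing. A
change of order $1/t$ in one rapidity moves that particle by a distance of order
one, while it hardly affects the particles it meets. Hence the angles of these
particles become independent, with the locally uniform intensity $\rho/\sigma$.
By Theorem~\ref{TGGE}, this is the GGE written in the dual variables. The Bethe
Ansatz relation \eqref{TBA} appears as the likelihood of a thinned Poisson
process.

Several questions remain open. The natural range of densities is $\eta<1$. We
used $\eta<1/3$ to dominate the accepted points by the unthinned process, and to
solve \eqref{dress} by iteration. The positive definiteness of $\phi$ may
replace both arguments. One would also like to start from independent
\emph{physical} momenta, or from any state of finite entropy per particle. This
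would require control of the duality map at time zero, in place of the exact
independence in \eqref{data}. Finally, the action-angle variables of \cite{Pu} are the
natural tool for the same problem on the half-line. There the reflected particles
interact with the incoming ones, and a boundary layer depending on the two
boundary couplings should form at the wall.

\end{document}
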